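# The range of the deficiency indices of ordinary differential operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the deficiency index conjecture: every pair of integers allowed by the classical inequalities is the pair of deficiency indices of a scalar symmetric differential expression on the half-line. In fact, every such pair can be obtained from any given expression of order at least three by a first-order perturbation with entire coefficients. We also determine all deficiency indices of expressions with nonnegative coefficients. In particular, $y^{(4)}-(p_1y')'+p_0y$ with $p_0,p_1\ge0$ need not be limit-point.

## 1. Results

Let $D=-i\,d/dx$. Let $\ell=\sum_{j=0}^Na_jD^j$, $N\ge2$, be formally symmetric, with $a_j\in C^\infty[0,\infty)$ and $a_N>0$. The deficiency indices of its minimal operator are
$$n_\pm=\dim\{y\in L^2(0,\infty):\ell y=\pm iy\}.$$
They determine whether self-adjoint realizations exist and how many boundary conditions these require. The theory of Weyl functions and spectral functions has been developed for arbitrary, possibly unequal, indices; see Mogilevskii [14]. We determine which indices occur.

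The classical restrictions (see [6, 7, 11]) are
$$\lceil N/2\rceil\le n_+\le N,\qquad \lfloor N/2\rfloor\le n_-\le N,\qquad n_+=N\iff n_-=N.\tag{1}$$
Call such pairs *admissible*. The deficiency index conjecture (see [7, 18]) asserts that all admissible pairs occur. For $N=2$ this goes back to Weyl. The main earlier results in higher order are the following.

- Glazman [9] realized all admissible equal pairs in even order.
- McLeod [13] found a fourth-order expression with unequal indices.
- Kogan and Rofe-Beketov [11] realized the admissible pairs with $|n_+-n_-|\le1$.
- Gilbert [8] showed that the difference can be arbitrarily large if the order is large enough.

The full statement is sometimes quoted as a fact, for example in the introduction of [1], but I know of no earlier proof. The analogous problem for block Jacobi matrices was solved by Dyukarev [4]. For first-order systems see [12].

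**Theorem A.** *Let $\ell$ be any expression as above of order $N\ge3$, and let $(m_+,m_-)$ be admissible. There are entire functions $p,q$, real on $\mathbb R$, such that*
$$\ell+pD+Dp+q$$
*has deficiency indices $(m_+,m_-)$.*

Thus the conjecture holds already for the expressions $D^N+pD+Dp+q$. The order of the perturbation is optimal for every $N\ge3$ (Remark 3).

Our second result concerns the expressions
$$\ell y=\sum_{j=0}^n(-1)^j(p_jy^{(j)})^{(j)},\qquad p_j\in C^\infty[0,\infty),\quad p_j\ge0,\quad p_n>0.\tag{2}$$
Here $n_+=n_-=:d$. Everitt's positive-coefficient problem asked whether always $d=n$. In order four this was proved under additional hypotheses, for example in [3, 5]. Kauffman [10] found a counterexample of order six, and Schultze [16] obtained $d=n+2k$ for $0\le k<n/2$. To my knowledge, order four, odd values of $d-n$, and the value $d=2n$ remained open.

**Theorem B.**

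*(a) For $n\ge2$, the deficiency indices of the expressions (2) are exactly $n,n+1,\dots,2n$.*

*(b) For $n\ge1$, those of the expressions (2) with $p_n\equiv1$ are exactly $n,n+1,\dots,2n-1$.*

In both proofs we treat the coefficients as controls and make the equation imitate a simpler one. Sections 2–4 prove Theorem A. Sections 5–6 are independent of them and prove Theorem B.

Throughout, $e_j$ are the standard basis vectors, $E_{rs}$ are the matrix units, and $A=\sum_jE_{j,j+1}$. The size of these matrices is determined by the context.

## 2. A normal form

Let $N\ge3$ and $n=\lfloor N/2\rfloor$. The unitary change of variable associated with $t=\int_0^xa_N^{-1/N}$ makes the leading coefficient $1$, on an interval $[0,b)$ with $b\le\infty$. The next coefficient is then real, and conjugation by a unimodular function removes it.

These operations preserve the form of the perturbation. They replace $(p,q)$ by $(\alpha_1p,\ q+\alpha_2p)$, with fixed smooth real functions $\alpha_1>0$ and $\alpha_2$. We therefore work on $[0,b)$ with $a_N=1$ and $a_{N-1}=0$.

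Put
$$J=\sum_jE_{j,N+1-j},\qquad B_0=E_{N1},\qquad B_1=E_{N-1,1}+E_{N2}.$$
The Hermitian matrix $J$ has signature $(\lceil N/2\rceil,\lfloor N/2\rfloor)$.

With $\hat y=(y,Dy,\dots,D^{N-1}y)^T$, Lagrange's identity reads
$$(\ell y)\bar z-y\,\overline{\ell z}=D(\hat z^*\Omega\hat y).$$
Here $\Omega(x)$ is Hermitian, and $J\Omega-I$ has nonzero entries only in positions $(r,s)$ with $r-s\ge2$. Define $P=(J\Omega)^{1/2}$ by the terminating binomial series. Then $P-I$ has the same shape, and $P^*JP=JP^2=\Omega$.

Set $Y=P\hat y+py\,e_N$, so that $Y_1=y$ and $Y_2=Dy$. The equation $(\ell+pD+Dp+q)y=\lambda y$ becomes
$$Y'=i\big(A+C(x)-pB_1+(\lambda-q)B_0\big)Y,\tag{3}$$
where $C$ is smooth, strictly lower triangular, and independent of $p,q,\lambda$.

The matrices $JA$, $JB_0$, $JB_1$ are Hermitian. So is $JC$, because $Y^*JY$ is conserved when $p=q=\lambda=0$. Hence
$$(Y^*JY)'=-2\operatorname{Im}\lambda\,|y|^2.\tag{4}$$
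For $\lambda=0$ the transfer matrices of (3) lie in the connected group
$$G=\{g:g^*Jg=J,\ \det g=1\}.$$
Its Lie algebra $\mathfrak g$ is a real form of $\mathfrak{sl}_N(\mathbb C)$, and so is simple.

## 3. Controllability of the model equation

A *control* is a pair $u=(p,q)\in C_c^\infty((0,L);\mathbb R^2)$, where $L>0$ is arbitrary. Let
$$T_u'(x)=i(A-pB_1-qB_0)T_u(x),\qquad T_u(0)=I,$$
and call $T_u:=T_u(L)$ the *endpoint* of $u$. Put
$$W_u=\operatorname{span}_{\mathbb R}\{T_u(x)^{-1}iB_jT_u(x):0\le x\le L,\ j=0,1\}.$$
By variation of constants, the derivative of the endpoint map at $u$ has range $T_uW_u$. Call $u$ *regular* if $W_u=\mathfrak g$. In that case the endpoint map, restricted to a suitable finite-dimensional affine family of controls through $u$, is a local diffeomorphism into $G$.

**Proposition 1.** *Every $g\in G$ is the endpoint of a regular control.*

Step 2 below is a version of the accessibility argument of control theory [17]. Steps 4 and 5 use the method of invariant sets in flag manifolds due to San Martin and Tonelli [15].

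**Proof.** Let $R$ be the closure of the set of all endpoints, and let $S$ be the open set of endpoints of regular controls. The control "$v$ followed by $u$" has endpoint $T_uT_v$, and its space $W$ is
$$W_v+T_v^{-1}W_uT_v.\tag{5}$$
Thus $R$ is a semigroup, and $S$ is stable under multiplication by endpoints on either side. Since $S$ is open, it follows that $RS\cup SR\subset S$.

By $L^1$ approximation of controls, $R$ contains $\exp it(A-pB_1-qB_0)$ for real constants $p,q$ and $t\ge0$. Taking limits, it also contains $\exp(itB_j)$.

*Step 1: $iA,iB_0,iB_1$ generate $\mathfrak g$.* The complex Lie algebra they generate contains $[A,B_0]=E_{N-1,1}-E_{N2}$, hence $E_{N2}$. It therefore contains the diagonal matrices $\operatorname{ad}_A^{N-1}E_{N1}$ and $\operatorname{ad}_A^{N-2}E_{N2}$. Their adjoint actions multiply $E_{j,j+1}$ by
$$(-1)^{j-1}\binom Nj\qquad\text{and}\qquad(-1)^j\binom{N-1}{j-1},$$
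respectively. The ratios $-j/N$ are distinct, so each summand $E_{j,j+1}$ of $A$ lies in the algebra. Together with $E_{N1}$, these generate $\mathfrak{sl}_N(\mathbb C)$.

*Step 2: $I\in\overline S$.* Fix an open neighbourhood of $I$. Among controls with endpoint in it, choose $u$ maximizing $\dim W_u$. If $T_v$ is close to $I$, then (5) and maximality give $W_v\subset T_v^{-1}W_uT_v$. Since $iB_0\in W_v$, we obtain
$$g\,iB_0\,g^{-1}\in W_u$$
for all $g\in R$ near $I$.

This applies to any product $g=\prod_m\exp(it_mX_m)$ with $X_m\in\{A,B_0,B_1\}$ and small $t_m\ge0$. By analyticity it holds for all real $t_m$, and hence for all $g\in G$ by Step 1. So $W_u$ contains a nonzero ideal of $\mathfrak g$, and $u$ is regular.

*Step 3: for each $1\le k\le n$, some $g\in S$ has simple eigenvalues satisfying*
$$|\mu_1|\ge\dots\ge|\mu_N|,\qquad|\mu_k|=|\mu_{k+1}|.\tag{6}$$
The characteristic polynomial of $A-pB_1-qB_0$ is $\xi^N+2p\xi+q$. Put $\sigma=(-1)^{n+k}$. For small real $\tau$, choose $p,q$ so that this polynomial is
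$$\xi^N+\tau\xi-\sigma\quad(N\text{ even}),\qquad \xi^N-\sigma\xi+\tau\quad(N\text{ odd}).$$
Let $g_\tau=\exp i(A-pB_1-qB_0)\in R$.

At $\tau=0$ the roots are those of $\xi^{2n}=\sigma$, together with $0$ if $N$ is odd. So the eigenvalues $e^{i\xi}$ of $g_0$ are simple. The two roots
$$\xi_\pm=-ie^{\pm ik\pi/(2n)}$$
give eigenvalues of equal modulus, and exactly $k-1$ eigenvalues have larger modulus.

If $k=n$, these two eigenvalues are unimodular. Spectra of elements of $G$ are invariant under $\mu\mapsto1/\bar\mu$, so simple unimodular eigenvalues remain unimodular under small perturbations in $G$. Take $g=g_0s$ with $s\in S$ near $I$.

If $k<n$, the continued roots satisfy $\xi_-(\tau)=-\overline{\xi_+(-\tau)}$. Hence
$$\operatorname{Im}\big(\xi_+(\tau)-\xi_-(\tau)\big)=\operatorname{Im}\big(\xi_+(\tau)-\xi_+(-\tau)\big).$$
Implicit differentiation gives
$$\xi_+'(0)=-\frac{\sigma\xi_+^2}{N}\quad(N\text{ even}),\qquad \xi_+'''(0)=-\frac{2\sigma N(N+1)}{(N-1)^3\xi_+^2}\quad(N\text{ odd}).$$
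These numbers are not real, because $\xi_+^2=-e^{ik\pi/n}$. So the difference of the two moduli $|e^{i\xi_\pm(\tau)}|$ has opposite signs at the ends of a small interval $[-\tau_0,\tau_0]$. On that interval the spectrum stays simple, and these two moduli stay separated from the others. All this persists for the path $g_\tau s\in S$ if $s\in S$ is close to $I$. The intermediate value theorem gives (6).

*Step 4: $S$ is transitive on isotropic flags.* Let $U=\{g:g^*Jg=J\}$. The set $\tilde S=\{\zeta s:|\zeta|=1,\ s\in S\}$ is an open subsemigroup of $U$.

Let $\mathcal F$ be the set of flags $V_1\subset\dots\subset V_n$ of $J$-isotropic subspaces with $\dim V_j=j$. It is a compact connected homogeneous space of $U$. The *$k$-fibre* of a flag consists of the flags differing from it at most in $V_k$. Any two flags are joined by a finite chain of such fibres; this is a standard consequence of the Bruhat decomposition.

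Let $\mathcal C\subset\mathcal F$ be a minimal nonempty closed $\tilde S$-invariant set. It has nonempty interior, because orbits of $\tilde S$ are open.

Fix $k$ and take $g$ as in (6). Decompose $\mathbb C^N=\bigoplus X_\rho$ according to the moduli $\rho$ of its eigenvalues. The spaces $X_\rho$ and $X_{\rho'}$ are $J$-orthogonal unless $\rho\rho'=1$. The eigenvectors in $X_1$ are mutually $J$-orthogonal and split it into definite subspaces $X_1^+\oplus X_1^-$. Let $h\in U$ act as $\rho$ on $X_\rho$. Then $h^{-1}g$ belongs to the compact connected subgroup
$$K=\prod_{\rho>1}U(X_\rho)\times U(X_1^+)\times U(X_1^-)$$
of $U$, which commutes with $h$. Here $U(X_\rho)$ is the unitary group of an inner product making the eigenvectors orthogonal, and it acts on $X_{1/\rho}$ by duality.

We have $hO\subset\tilde S$ for some nonempty open $O\subset K$. In a compact connected group, $O^j=K$ for all large $j$. Therefore
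$$h^jK\subset\tilde S\quad\text{for all large }j.\tag{7}$$

Let $\mathcal F_h$ consist of the flags that have each space $X_{\ge\rho}=\bigoplus_{\rho'\ge\rho}X_{\rho'}$, for the moduli $\rho>1$, among their members. Such a flag amounts to a full flag in each $X_\rho$ with $\rho>1$ and a maximal isotropic flag in $X_1$. So $K$ is transitive on $\mathcal F_h$. By (6), none of these spaces $X_{\ge\rho}$ has dimension $k$. Thus $\mathcal F_h$ is a union of $k$-fibres.

For a dense set of flags $f$, all limit points of $h^jf$ lie in $\mathcal F_h$. Indeed, it suffices that $V_m$ be complementary to $\bigoplus_{\rho'<\rho}X_{\rho'}$ whenever $m=\dim X_{\ge\rho}$ and $\rho>1$. This fails only on a proper analytic subset. Consequently $\mathcal C$ meets $\mathcal F_h$, and by (7) it contains $\mathcal F_h$.

The set of flags whose whole $k$-fibre lies in $\mathcal C$ is therefore nonempty. It is invariant. It is closed because forgetting $V_k$ is an open map. By minimality it equals $\mathcal C$. This holds for every $k$, so $\mathcal C=\mathcal F$.

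Every orbit $\tilde Sf$ is thus dense, and meets the open set $\tilde S^{-1}f'$ for any $f'$. This proves transitivity.

*Step 5: $S=G$.* Perturb an element $h^j\in\tilde S$. In a suitable basis, in which the form still has matrix $J$, we obtain an element $a\in\tilde S$ that is diagonal with strictly decreasing positive entries. Let $w\in U$ reverse this basis, so that $aw=wa^{-1}$.

By Step 4, some $s\in\tilde S$ takes the standard flag $f_0$ to $wf_0$. Then $s=w\beta$ with $\beta$ upper triangular. If $\beta_0$ is the diagonal part of $\beta$, then
$$a^jsa^j=wa^{-j}\beta a^j\longrightarrow w\beta_0.$$
Since $SRS\subset S$, we get $w\beta_0=a(w\beta_0)a\in\tilde S$. The matrix $(w\beta_0)^2$ is diagonal with unimodular entries, because $\beta_0\in U$.

So $S$ contains an element whose inverse is a limit of its positive powers, and hence lies in $R$. Thus $I\in RS\subset S$. An open semigroup containing the identity of a connected group is the whole group. ∎

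## 4. Proof of Theorem A

For $0\le s<t<b$, consider the transfer matrices of (3) from $s$ to $t$, as functions of $\lambda$, for all real $p,q\in C_c^\infty(s,t)$. Let $\mathcal T[s,t]$ be their closure under locally uniform convergence in $\lambda$. Clearly $\mathcal T[x,t]\,\mathcal T[s,x]\subset\mathcal T[s,t]$.

**Proposition 2.** *If $H\ge0$ and $\operatorname{tr}(HJ)=0$, then $\exp(i\lambda HJ)\in\mathcal T[s,t]$ for every interval $[s,t]$.*

**Proof.** *Rescaling.* Fix $x\in(s,t)$ and $g\in G$. Choose a regular control on $[0,L]$ with endpoint $g$. Put
$$\Delta_\varepsilon=\operatorname{diag}\big(\varepsilon^{(N+1)/2-j}\big)_{j=1}^N\in G,$$
so that $\Delta_\varepsilon^{-1}E_{jk}\Delta_\varepsilon=\varepsilon^{j-k}E_{jk}$. Substitute
$$Y(x+\varepsilon\tau)=\Delta_\varepsilon\tilde Y(\tau),\qquad p=\varepsilon^{1-N}\tilde p(\tau),\qquad q=\varepsilon^{-N}\tilde q(\tau).$$
Equation (3) becomes
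$$\tilde Y'=i\big(A+C_\varepsilon(\tau)-\tilde pB_1+(\varepsilon^N\lambda-\tilde q)B_0\big)\tilde Y,$$
where $iC_\varepsilon\in\mathfrak g$ depends smoothly on $\varepsilon$ and vanishes at $\varepsilon=0$.

By the implicit function theorem, for small $\varepsilon$ a small change of the control makes the endpoint at $\lambda=0$ exactly $g$. Hence
$$\Delta_\varepsilon\big(g+O(\varepsilon^N)\big)\Delta_\varepsilon^{-1}\in\mathcal T[x,x+\varepsilon L],\tag{8}$$
with an error that is locally uniform in $\lambda$.

*Inserting constant matrices.* We claim that
$$\mathcal T[x,t]\;g\;\mathcal T[s,x]\subset\mathcal T[s,t]\qquad(g\in G).\tag{9}$$
It suffices to consider actual transfer matrices $T_1$ on $[s,x]$ and $T_2$ on $[x,t]$. The perturbation defining $T_2$ vanishes near $x$. Its restriction therefore gives $T_{2,\varepsilon}\in\mathcal T[x+\varepsilon L,t]$ with $T_{2,\varepsilon}\to T_2$.

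Conjugation by $\Delta_\varepsilon$ enlarges entries by a factor of at most $\varepsilon^{1-N}$. So if $g$ is diagonal, the matrix in (8) is $g+O(\varepsilon)$. This proves (9) for diagonal $g$.

For general $g$, use the diagonal case to insert $\Delta_\varepsilon$ at $x$ and $\Delta_\varepsilon^{-1}$ at $x+\varepsilon L$. By (8), we obtain $T_{2,\varepsilon}(g+O(\varepsilon^N))T_1\in\mathcal T[s,t]$, which proves (9).

Letting $x$ tend to $s$ or $t$ shows that $\mathcal T[s,t]$ is invariant under left and right multiplication by $G$.

*Averaging.* Divide $[s,t]$ into intervals of length $\delta$, with unperturbed transfer matrices $U_j(\lambda)$. The set $\mathcal T$ of the $j$-th interval contains
$$gU_j(0)^{-1}U_j(\lambda)g^{-1}=I+i\lambda\delta\,gB_0g^{-1}+O(\delta^2).$$
Multiplying these and letting $\delta\to0$ gives $\exp(i\lambda(t-s)gB_0g^{-1})\in\mathcal T[s,t]$.

Now $gB_0g^{-1}=(ge_N)(ge_N)^*J$. By Witt's theorem, $ge_N$ is, up to a phase, an arbitrary nonzero isotropic vector. Thus $\exp(i\lambda vv^*J)$ belongs to every $\mathcal T[s,t]$ whenever $v^*Jv=0$.

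The intersection of all the sets $\mathcal T[s,t]$ is a closed semigroup. By the Lie product formula, it contains $\exp(i\lambda HJ)$ whenever $H$ is a sum of matrices $vv^*$ with isotropic $v$.

Every $H$ in the statement is such a sum. To see this, let $f_j$ be an orthonormal eigenbasis of the traceless Hermitian matrix $H^{1/2}JH^{1/2}$. All the vectors $v=H^{1/2}\sum_j\pm f_j$ are isotropic, and the average of $vv^*$ over the signs is $H$. ∎

**Proof of Theorem A.** Use an orthonormal basis in which $J=\operatorname{diag}(\sigma_j)$ with $\sigma_j=\pm1$. Put $r_+=N-m_-$ and $r_-=N-m_+$. By (1), there are at least $r_\pm$ indices with $\sigma_j=\pm1$, and $r_+,r_-$ are both zero or both positive.

Let $H=\operatorname{diag}(h_j)$, where $h_j=1/r_+$ for $r_+$ of the indices with $\sigma_j=1$, $h_j=1/r_-$ for $r_-$ of the indices with $\sigma_j=-1$, and $h_j=0$ otherwise. Then $\operatorname{tr}(HJ)=0$. For $\lambda=\pm i$, put
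$$M=\exp(i\lambda HJ)=\operatorname{diag}(e^{\mp\sigma_jh_j}).$$
Both $M$ and $M^{-1}$ have norm at most $e$.

Choose $0=x_0<x_1<\dots\to b$. By Proposition 2, there are smooth real $p,q$ whose transfer matrices $T_k$ over $[x_{k-1},x_k]$ satisfy
$$\|T_k-M\|<e^{-4k}\qquad(k\ge1,\ \lambda=\pm i).\tag{10}$$
Each inequality survives a sufficiently small uniform change of $p,q$ on the corresponding interval. Carleman's theorem [2] says that a continuous real function on $\mathbb R$ can be approximated by a real entire function within any positive continuous error function. Applying it in the original variable, we make the original $p,q$ entire while keeping (10).

Write $T_k\cdots T_1=M^kZ_k$. Then
$$\|Z_kZ_{k-1}^{-1}-I\|=\|M^{-k}(T_k-M)M^{k-1}\|\le e^{-2k}.$$
So $Z_k=Z+O(e^{-2k})$ with $Z$ invertible. For a solution of (3), put $w=ZY(0)$. Then $Y(x_k)=M^kw+O(e^{-k})$, and (4) gives
$$\mp2\int_0^{x_k}|y|^2=\sum_j\sigma_j|w_j|^2e^{\mp2k\sigma_jh_j}+O(1).$$
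For $\lambda=i$, this is bounded exactly when $w_j=0$ for the $r_-$ indices with $\sigma_j=-1$ and $h_j>0$. Hence $n_+=N-r_-=m_+$. In the same way, $n_-=N-r_+=m_-$. ∎

**Remark 3 (a potential alone does not suffice).** Let $q$ be real. For even $N$, the expression $D^N+q$ is real and has equal indices. For $N=2n+1$, it always has $n_+=n+1$, as we now show.

Let $y\in L^2$ solve the equation with $\lambda=i$. Let $\chi\ge0$ be a translate of a fixed bump function, and put $\gamma_j=\|\chi^jy^{(j)}\|_{L^2(\operatorname{supp}\chi)}$. Integration by parts gives $\gamma_j^2\le C\gamma_{j-1}(\gamma_j+\gamma_{j+1})$. Hence $\gamma_j\le\eta\gamma_n+C_\eta\gamma_0$ for $j<n$ and any $\eta>0$. It also gives
$$\int\chi^{2n}Y^*JY=\int\chi^{2n}\sum_{j+k=2n}D^jy\,\overline{D^ky}\ \ge\ N\gamma_n^2-C\gamma_n\sum_{j<n}\gamma_j\ \ge\ -C'\gamma_0^2.$$
The right side tends to $0$ as $\chi$ moves to infinity. Since $Y^*JY$ is nonincreasing, $Y(0)^*JY(0)\ge0$. The signature of $J$ now forces $n_+\le n+1$.

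## 5. Nonnegative coefficients: the upper bound and order four

From now on $\ell$ has the form (2), and solutions are real. Put $Y=(y,y',\dots,y^{(n-1)})^T$. The equation $\ell y=0$ is equivalent to
$$Y'=AY+p_n^{-1}E_{nn}Z,\qquad Z'=\operatorname{diag}(p_0,\dots,p_{n-1})Y-A^TZ.\tag{11}$$
We also use (11) for piecewise smooth coefficients, with $Y,Z$ continuous. On compact intervals its solutions depend continuously on $(p_0,\dots,p_{n-1},1/p_n)\in L^1$.

Write $\|\cdot\|_I$ for the $L^2(I)$ norm, and put $Q_I(y)=\int_I\sum_jp_j(y^{(j)})^2$. Let $\mathcal V$ be the $n$-dimensional space of solutions with $Y(0)=0$. For $y\in\mathcal V$,
$$Y(x)^TZ(x)=Q_{[0,x]}(y).$$
So $y\mapsto Y(x)$ is an isomorphism $\mathcal V\to\mathbb R^n$ for each $x>0$. Also, $y$ minimizes $Q_{[0,x]}$ among $H^n$ functions with the same $Y(0)$ and $Y(x)$.

**Lemma 4.** *If $\mathcal V\cap L^2\ne\{0\}$, then $d>n$. If $p_0\ge1$, then $d=n+\dim(\mathcal V\cap L^2)$.*

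**Proof.** The domain of the Friedrichs extension $L_F$ has codimension $d$ in the maximal domain. It lies in the subspace $\{Y(0)=0\}$, which has codimension $n$. If $d=n$, the two coincide. Every $y\in\mathcal V\cap L^2$ then satisfies $\int p_n(y^{(n)})^2\le(L_Fy,y)=0$, and so vanishes.

If $p_0\ge1$, the minimal operator is at least $1$, so $d$ is the dimension of the space of $L^2$ solutions of $\ell y=0$. On that space $y\mapsto Y(0)$ is onto: use $y=f-L_F^{-1}\ell f$ with $f$ smooth and of bounded support. The kernel of this map is $\mathcal V\cap L^2$. ∎

**Proposition 5.** *If $p_n\equiv1$, then $d\le2n-1$.*

**Proof.** Adding $1$ to $p_0$ does not change $d$. By Lemma 4, it is enough to rule out $\mathcal V\subset L^2$. Suppose this inclusion holds.

Let $\mathbf Y,\mathbf Z$ be the matrices formed from a basis of $\mathcal V$, and put
$$\Pi=\mathbf Z\mathbf Y^{-1},\qquad w=|\det\mathbf Y|.$$
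The matrix $\Pi(x)$ is symmetric and positive definite. The number $\xi^T\Pi(x)\xi$ is the minimum of $Q_{[0,x]}$ subject to $Y(0)=0$ and $Y(x)=\xi$. Moreover,
$$\frac{w'}w=\Pi_{nn}>0,\qquad y^{(n)}=\sum_j\Pi_{nj}\,y^{(j-1)}\quad(y\in\mathcal V).\tag{12}$$

Fix $x>0$ and replace $p_0,\dots,p_{n-1}$ by zero to the right of $x$. This can only decrease $\Pi$, and therefore $w$. For the modified equation,
$$\mathbf Y(x+t)=e^{tA}\big(I+\Gamma_t\Pi(x)\big)\mathbf Y(x),\qquad\Gamma_t=\int_0^te^{-sA}E_{nn}e^{-sA^T}ds.$$
For the original equation we conclude that
$$\frac{w(x+t)}{w(x)}\ge\det\big(I+\Gamma_t\Pi(x)\big)\ge1+\operatorname{tr}\big(\Gamma_t\Pi(x)\big).$$
Here $\Gamma_1>0$ and $\Gamma_t=\Lambda_t\Gamma_1\Lambda_t$, with $\Lambda_t=\operatorname{diag}(t^{n-j+1/2})$. Thus $w(x+t)\le2w(x)$ implies $|\Pi_{nj}(x)|\le Ct^{-(n-j+1)}$, where $C$ depends only on $n$.

Suppose that $w(x+2t)\le2w(x)$. These bounds then hold throughout $[x,x+t]$. For $y\in\mathcal V$, the function $f(s)=y(x+ts)$ satisfies
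$$|f^{(n)}|\le C\sum_{j<n}|f^{(j)}|\quad\text{on }[0,1],$$
by (12). Gronwall's inequality and the Arzelà–Ascoli theorem give a constant $c=c(n)>0$ with $\|f\|_{[0,1]}^2\ge c\sum_{j<n}|f^{(j)}(0)|^2$ for all such $f$. Hence
$$\|y\|_{(0,\infty)}^2\ge c\sum_{j<n}t^{2j+1}|y^{(j)}(x)|^2\qquad(y\in\mathcal V).$$
Taking determinants of these quadratic forms gives $t^{n^2}w(x)^2\le C'$, with $C'$ independent of $x$ and $t$.

So, starting from any $x>0$, the function $w$ doubles within a distance $C''w(x)^{-2/n^2}$. The successive doubling distances have a finite sum. Then $w$ is unbounded on a bounded interval, which is impossible. ∎

**Proposition 6.** *There are smooth $p_0,p_1\ge0$ for which $y^{(4)}-(p_1y')'+p_0y$ has $d=3$.*

**Proof.** By Lemma 4 and Proposition 5, it suffices to construct a nonzero $y\in\mathcal V\cap L^2$. The equation is
$$y'''-u=p_1y',\qquad u'=-p_0y.$$
Start with $y=x^2(x-1)$ and $p_0=p_1=0$ on $[0,1]$.

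Suppose that the construction has reached a simple zero of $y$, near which $y$ is a cubic and $p_0=p_1=0$. Translate this point to $0$. By linearity we may assume $y'(0)>0$. Let $\eta>0$.

Extend $y$ smoothly to $[0,1]$ so that it equals the same cubic on a short interval $[0,\delta]$, satisfies $y'>0$ and $y<\eta$ throughout, and is linear with slope less than $\eta$ near $1$. Choose
$$V>\max\Big(96\eta,\ \max_{[0,1]}|y'''|\Big).$$
For $x\ge1$, continue $y$ by $y'''=-V\theta$. Here $\theta$ is smooth, $0\le\theta\le1$, $\theta=0$ near $1$, and $\theta=1$ for $x\ge1+\varepsilon$. Take $\varepsilon\le1/2$ so small that $y'>0$ on $[0,1+\varepsilon]$.

Let $u$ be smooth and nonincreasing, equal to $y'''(0)$ near $0$ and to $-V$ for $x\ge\delta$. Define
$$p_0=-u'/y,\qquad p_1=(y'''-u)/y'$$
on $(0,1+\varepsilon]$, and set both equal to zero afterwards. These functions are smooth, nonnegative, and vanish near $0$. The equation holds.

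The function $y$ is concave beyond $1$, and $y(2)\le2\eta-V/48<0$. Its next zero is therefore simple and lies in $(1+\varepsilon,2)$. Up to that zero, $0\le y\le2\eta$. Near it, $y$ is a cubic and the coefficients vanish.

Repeat this step with $\eta=2^{-k}$, $k=1,2,\dots$. Each step has length between $1$ and $2$, so $y$ is defined on $[0,\infty)$ and lies in $L^2$. ∎

## 6. Nonnegative coefficients: the remaining values

Let $\nu\ge2$. We make an expression of order $2\nu$ with positive coefficients imitate an arbitrary equation
$$y^{(\nu)}=\sum_{j=0}^{\nu-2}c_j(x)y^{(j)},\qquad c_j\text{ smooth and real}.\tag{13}$$

Take positive piecewise smooth $p_0,\dots,p_\nu$ on $[s,t]$. Consider the solutions of (11), with $\nu$ in place of $n$, that satisfy $Z(s)=0$. They have the form
$$y(x)=r(x)Y(s),\qquad Y(t)=MY(s),$$
where $r$ is a row of $\nu$ functions. Call $(r,M)$ the *response* of the coefficients. Let $\mathcal P[s,t]$ be the closure of the set of responses, using the $L^2$ norm for $r$. A linear equation of order $\nu$ also has a response, defined by the same formulas.

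**Lemma 7.** *The response of (13) belongs to $\mathcal P[s,t]$.*

**Proof.** *Concatenation.* Given coefficients on two adjacent intervals, multiply those on the second by a large constant. This has the same effect on $y$ as dividing $Z$ at the junction by that constant. In the limit, responses $(r_1,M_1)$ and $(r_2,M_2)$ combine to the response with matrix $M_2M_1$ and with row $r_1$ followed by $r_2M_1$. So the sets $\mathcal P$ are closed under concatenation.

*Alternating signs.* Let $k_0,\dots,k_{\nu-1}>0$ be constants and let $k_\nu=1$. Take $p_j=k_j\omega^{-j}e^{\omega x}$ and write $Z_j=\omega^{-j}e^{\omega x}W_j$. With $K=\operatorname{diag}(k_0,\dots,k_{\nu-1})$, system (11) gives
$$Y'=AY+E_{\nu\nu}W,\qquad W(x)=\int_s^x\omega e^{-\omega(x-\tau)(I+A^T)}KY(\tau)\,d\tau.$$
The kernel has $L^1$ norm bounded independently of $\omega$. By Gronwall's inequality, $Y$ and $Y'$ are uniformly bounded. Hence $W-(I+A^T)^{-1}KY\to0$ boundedly on $(s,t]$ as $\omega\to\infty$. So $Y$ converges uniformly to the corresponding solution of
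$$\sum_{j=0}^\nu(-1)^jk_jy^{(j)}=0.\tag{14}$$
The response of (14) therefore lies in $\mathcal P$. By closure, this remains true when some $k_j$ with $j<\nu$ vanish.

*Arbitrary signs.* Call $M$ a *jump* if there are $(r_m,M_m)\in\mathcal P[0,\varepsilon_m]$ with $\varepsilon_m\to0$, $\|r_m\|\to0$ and $M_m\to M$. Products of jumps are jumps. We use (14) twice, each time with only one nonzero lower coefficient.

First take $k_{j-1}=\kappa/\varepsilon$ on an interval of length $\varepsilon$. This gives the jumps
$$I+(-1)^{\nu-j}\kappa E_{\nu j}\qquad(1\le j<\nu,\ \kappa\ge0).$$

Next take $k_{\nu-2}=\omega^2$ on an interval of length $\pi/\omega-\kappa/\omega^2$, with any real $\kappa$. Then $y^{(\nu-2)}$ is a uniformly bounded harmonic oscillation. Letting $\omega\to\infty$ gives the jumps
$$F(I+\kappa E_{\nu,\nu-1}),\qquad F=\operatorname{diag}(1,\dots,1,-1,-1).$$

We have $F^2=I$, and $FE_{\nu j}F=-E_{\nu j}$ for $j\le\nu-2$. So every matrix $I+\sum_{j<\nu}\kappa_jE_{\nu j}$ with real $\kappa_j$ is a jump.

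Finally, interrupt the flow of $y^{(\nu)}=0$ at the points $x_m$ of a partition of step $\delta$ by the jumps $I+\delta\sum_{j<\nu}c_{j-1}(x_m)E_{\nu j}$. By concatenation and closure, the resulting response lies in $\mathcal P[s,t]$. As $\delta\to0$, this Euler scheme converges to (13). ∎

**Lemma 8.** *For each $0\le m\le\nu$, some equation (13) has exactly $m$ linearly independent solutions in $L^2(1,\infty)$.*

**Proof.** For $m=0$, take $y^{(\nu)}=0$. For $0<m<\nu$, take constant coefficients with $m$ negative and $\nu-m$ positive characteristic roots whose sum is zero.

For $m=\nu$, consider the $L^2$ functions
$$e^{-(\nu-1)x/2}\exp\big(i(2j-\nu-1)e^x\big),\qquad j=1,\dots,\nu.$$
Their span is invariant under conjugation, and their Wronskian is a nonzero constant. They therefore form a fundamental system of an equation (13). ∎

**Proof of Theorem B.** The stated bounds follow from (1) and Proposition 5. The value $d=n$ is attained by $(-1)^ny^{(2n)}$. With Proposition 6, this settles (b) for $n\le2$. We treat the remaining cases together:

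- in case (a), put $\nu=n\ge2$;
- in case (b), put $\nu=n-1\ge2$ and keep $p_n\equiv1$.

Fix $0\le m\le\nu$. By Lemma 4, it suffices to construct coefficients with $p_0\ge1$ and $\dim(\mathcal V\cap L^2)=m$. Let $\psi$ be a row forming a real fundamental system of the equation in Lemma 8, and let $\Psi$ be its Wronski matrix.

Set all coefficients equal to $1$ on $[0,1]$. Suppose that they have been defined on $[0,k]$, are smooth and positive, equal $1$ near $k$, and satisfy $p_0\ge1$.

Let $\mathbf y_k$ be the row of $\nu$ elements of $\mathcal V$ whose derivatives of orders less than $\nu$ at $k$ form the matrix $\Psi(k)$. In case (b), require also that $\mathbf y_k^{(\nu)}(k)=0$, and let $z_k\in\mathcal V$ be the solution with $Y(k)=e_n$. On $[0,k]$, these functions are determined by the coefficients already chosen.

**Claim.** *For any $\eta_k>0$, the coefficients can be extended to $[0,k+1]$, with the same properties, so that*
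$$\|\mathbf y_{k+1}-\mathbf y_k\|_{[0,k]}+\|\mathbf y_{k+1}-\psi\|_{[k,k+1]}<\eta_k\tag{15}$$
*and, in case (b),*
$$\|z_k\|_{[k,k+1]}>1/\eta_k.\tag{16}$$

*Proof of the claim.* Put $I_k=[k,k+1]$. By Lemma 7 and $L^1$ continuity, there are smooth positive $\tilde p_0,\dots,\tilde p_\nu$ on $I_k$, equal to $1$ near $k$, whose response $(r,M)$ is as close as we wish to
$$\big(\psi\Psi(k)^{-1},\ \Psi(k+1)\Psi(k)^{-1}\big).\tag{17}$$
In particular, $M$ is invertible. Let $\tilde Q$ be the quadratic form of these coefficients on $H^\nu(I_k)$. Put $p_j=\omega^2\tilde p_j$ on $I_k$ for $j\le\nu$, and let $\omega\to\infty$.

Let $y_\omega$ be a component of $\mathbf y_{k+1}$, and let $\xi$ be the corresponding column of $\Psi(k+1)$. The function $y_*=rM^{-1}\xi$ solves the Euler equation of $\tilde Q$ with the natural boundary conditions at $k$. Hence
$$\tilde Q(f)=\tilde Q(y_*)+\tilde Q(f-y_*)\tag{18}$$
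for every $f\in H^\nu(I_k)$ whose derivatives of orders less than $\nu$ at $k+1$ are $\xi$.

For any fixed smooth $f$ on $[0,k+1]$ with the same $Y(0)$ and $Y(k+1)$ as $y_\omega$, the minimum principle gives
$$\omega^2\tilde Q(y_\omega)\le Q_{[0,k+1]}(f)=\omega^2\tilde Q(f)+O(1).$$
Such functions $f$ approximate $y_*$ in $H^\nu(I_k)$. This includes case (b), since the extra condition $f^{(\nu)}(k+1)=0$ does not affect density in $H^\nu$. By (18),
$$y_\omega\to y_*\quad\text{in }H^\nu(I_k).\tag{19}$$
In particular, the derivatives of $y_\omega$ of orders less than $\nu$ at $k$ tend to $M^{-1}\xi$.

In case (b), we also need the estimate
$$\omega\,|y^{(\nu)}(k)|\le C\big(|Y(k)|+\|y\|_{I_k}\big)\qquad(y\in\mathcal V),\tag{20}$$
with $C$ independent of large $\omega$. Just to the right of $k$, the equation has a solution $e^{-\mu x}$, where $\mu\sim\omega$ is a real root of
$$\mu^2=\omega^2\big(1-\mu^{-2}+\dots+(-1)^\nu\mu^{-2\nu}\big).$$
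Put $\phi=\chi\,\mu^{-\nu}e^{-\mu(x-k)}$. Here $\chi$ is a fixed cutoff, equal to $1$ near $k$ and supported in a short interval on which all $\tilde p_j=1$. Then $\|\ell\phi\|_{I_k}\to0$.

At $k$, we have $Y_\phi=O(1)$ and $Z_{\phi,n}=\pm\mu$. For $j\le\nu$, we have $Y_{\phi,j}=O(\mu^{-1})$, and (11) gives
$$-\mu Z_{\phi,j}=\omega^2Y_{\phi,j}-Z_{\phi,j-1},\qquad Z_{\phi,0}=0.$$
Thus $Z_{\phi,j}=O(1)$ for $j\le\nu$. Also $|Z(k)|\le C|Y(k)|$ on $\mathcal V$, since the coefficients on $[0,k]$ are fixed. Green's formula
$$\big|Y^TZ_\phi-Z^TY_\phi\big|(k)=\Big|\int_{I_k}y\,\ell\phi\Big|$$
now gives (20).

Applied to $z_k$, estimate (20) gives (16) for large $\omega$. Applied to $y_\omega$ and combined with (19), it gives $y_\omega^{(\nu)}(k)\to0$.

In both cases, therefore, $\mathbf y_{k+1}$ tends to $\mathbf y_k\Psi(k)^{-1}M^{-1}\Psi(k+1)$ on $[0,k]$, and to $rM^{-1}\Psi(k+1)$ on $I_k$. Choosing first $(r,M)$ close to (17) and then $\omega$ large gives (15), as well as $p_0\ge1$.

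Finally, modify the coefficients on very short subintervals at the ends of $I_k$ so that they are smooth and equal $1$ near both ends, keeping positivity and $p_0\ge1$. By $L^1$ continuity, the strict inequalities survive. This proves the claim.

Apply the claim successively with $\eta_k\le2^{-k}\eta$. In case (b), require also that
$$1/\eta_k\ge k\,\big(1+\|\psi\|_{I_k}\big)\,\|z_k\|_{[0,1]}.\tag{21}$$
By (15), the rows $\mathbf y_k$ converge in the finite-dimensional space $\mathcal V^\nu$ to a row $\mathbf y$. For small $\eta$, this row is close to $\mathbf y_1$ on $[0,1]$, so its components are independent. Moreover,
$$\|\mathbf y-\psi\|_{I_k}\le\sum_{j\ge k}\eta_j\le2^{1-k}\eta.$$
Thus $\mathbf y-\psi\in L^2(1,\infty)$, and the span of the components of $\mathbf y$ meets $L^2$ in dimension exactly $m$.

In case (a), this span is $\mathcal V$, and we are done. In case (b), it has codimension one in $\mathcal V$. If an $L^2$ element of $\mathcal V$ lay outside it, we would have
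$$\|z\|_{I_k}\le C\big(1+\|\psi\|_{I_k}\big)\|z\|_{[0,1]}$$
for all $z\in\mathcal V$ and all $k$. This contradicts (16) and (21). So $\dim(\mathcal V\cap L^2)=m$ in both cases, and $d=n+m$. ∎

## References

1. K. V. Alice, V. Krishna Kumar, A. Padmanabhan, *On the limit-classifications of even and odd-order formally symmetric differential expressions*, arXiv:math/0403128.
2. T. Carleman, *Sur un théorème de Weierstrass*, Ark. Mat. Astr. Fys. 20B (1927).
3. A. Devinatz, *Positive definite fourth order differential operators*, J. London Math. Soc. (2) 6 (1973).
4. Yu. M. Dyukarev, *Deficiency numbers of symmetric operators generated by block Jacobi matrices*, Sb. Math. 197 (2006); see also Sb. Math. 201 (2010), 1791–1800.
5. W. N. Everitt, *Some positive definite differential operators*, J. London Math. Soc. 43 (1968).
6. W. N. Everitt, *Integrable-square solutions of ordinary differential equations (III)*, Quart. J. Math. 14 (1963).
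7. W. N. Everitt, L. Markus, *Boundary Value Problems and Symplectic Algebra for Ordinary Differential and Quasi-Differential Operators*, AMS, 1999.
8. R. C. Gilbert, *A class of symmetric ordinary differential operators whose deficiency numbers differ by an integer*, Proc. Roy. Soc. Edinburgh A 82 (1978).
9. I. M. Glazman, *On the theory of singular differential operators*, Uspekhi Mat. Nauk 5 (1950).
10. R. M. Kauffman, *On the limit-$n$ classification of ordinary differential operators with positive coefficients*, Proc. London Math. Soc. (3) 35 (1977).
11. V. I. Kogan, F. S. Rofe-Beketov, *On the question of the deficiency indices of differential operators with complex coefficients*, Proc. Roy. Soc. Edinburgh A 72 (1975); *On square-integrable solutions of symmetric systems of differential equations of arbitrary order*, ibid. 74 (1976).
12. M. Lesch, M. Malamud, *On the deficiency indices and self-adjointness of symmetric Hamiltonian systems*, J. Differential Equations 189 (2003).
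13. J. B. McLeod, *The number of integrable-square solutions of ordinary differential equations*, Quart. J. Math. 17 (1966).
14. V. Mogilevskii, *Minimal spectral functions of an ordinary differential operator*, arXiv preprint, 2010.
15. L. A. B. San Martin, P. A. Tonelli, *Semigroup actions on homogeneous spaces*, Semigroup Forum 50 (1995).
16. B. Schultze, *On singular differential operators with positive coefficients*, Proc. Roy. Soc. Edinburgh A 120 (1992).
17. H. J. Sussmann, V. Jurdjevic, *Controllability of nonlinear systems*, J. Differential Equations 12 (1972).
18. A. Wang, A. Zettl, *Ordinary Differential Operators*, AMS, 2019.
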